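# Clique-sums and $\ell_1$ embeddings of minor-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gupta, Newman, Rabinovich and Sinclair conjectured that graphs excluding a fixed minor embed into $\ell_1$ with constant distortion. For planar graphs whose terminals lie on few faces, Filtser bounded the distortion by the square root of the logarithm of the number of faces. A recent preprint of OpenAI gives a constant for all planar graphs. For $K_r$-minor-free graphs the best bound has remained $O_r(\sqrt{\log n})$, and the obstacle is the clique-sum operation.

We prove constant distortion for all clique-sums of planar graphs and graphs of bounded treewidth. This settles the conjecture for $K_5$, and for every excluded minor that can be drawn with one crossing. For every $r$ we improve the general bound to $O_r((\log n\log\log n)^{1/3})$. The same bounds hold for the multicommodity flow-cut gap. The full conjecture remains open.

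## 1 Introduction

A weighted graph $G$ with shortest path metric $d$ embeds into $\ell_1$ with *distortion* $D$ if some map $f$ satisfies $d(x,y)\le\|f(x)-f(y)\|_1\le D\,d(x,y)$ for all vertices $x,y$. The worst distortion over all edge lengths equals the worst flow-cut gap of $G$ [LLR95, GNRS04]. The GNRS conjecture [GNRS04] asserts that it is bounded on every proper minor-closed family.

Rao [Rao99] proved the bound $O(\sqrt{\log n})$ for planar graphs, and his method extends to any excluded minor. Filtser [Fil20] replaced $n$, for planar graphs, by the number of faces needed to cover the terminals. In September 2026, two preprints of OpenAI proved constant distortion for planar graphs [OAI26a] and for bounded treewidth [OAI26b]. They deduce the same for almost-embeddable graphs, and leave clique-sums open. To our knowledge, nothing better than $O(\sqrt{\log n})$ was known even for $K_5$-minor-free graphs.

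We bound the distortion in terms of the number of complicated summands. The *torso* of a node in a tree decomposition is the graph induced on its bag, with each intersection with a neighboring bag made into a clique. A *$k$-decomposition* is a tree decomposition in which adjacent bags share at most $k$ vertices and every torso is $k$-almost-embeddable. By Robertson and Seymour [RS03], every $K_r$-minor-free graph has a $k$-decomposition with $k=k(r)$. Call a node *exceptional* if its torso is nonplanar and has more than $k$ vertices.

**Theorem 1.** *Let $G$ be a weighted $K_r$-minor-free graph with a $k$-decomposition that has $\gamma$ exceptional nodes. Put $L=\log(\gamma+4)$. Then $G$ embeds into $\ell_1$ with distortion $O_{r,k}((L\log L)^{1/3})$.*

The two extremes are $\gamma=0$ and $\gamma\le n$.

**Corollary 2.** *Clique-sums of planar graphs and graphs of treewidth less than $k$ embed into $\ell_1$ with distortion $O_k(1)$. In particular, if $H$ can be drawn in the plane with at most one crossing, then $H$-minor-free graphs embed with distortion $O_H(1)$. This includes $H=K_5$ and $H=K_{3,3}$.*

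**Corollary 3.** *In a weighted $K_r$-minor-free graph, any set of $q\ge4$ terminals embeds into $\ell_1$ with distortion $O_r((\log q\log\log q)^{1/3})$.*

The flow-cut gap obeys the same bounds, with $q$ the number of vertices that carry demand. Our proofs use the embeddings of [OAI26a] as black boxes. Unlike [Fil20], we do not claim a polynomial time construction.

### 1.1 Technical Ideas

If the torsos are embedded separately and the embeddings are added, an edge pays for every ancestor of its bag. We avoid this in three steps.

*Planar torsos cost nothing.* We show that any nonexpansive map from three cofacial vertices into $\ell_1$ extends to the whole planar graph. The extension is still nonexpansive, and it separates the other vertices up to a constant factor. For two vertices we apply the planar theorem to an iterated edge replacement, in the spirit of Lee and Raghavendra [LR10]. For three vertices we contract a ball around one of them and average the three choices. A pair missed by all three yields a $K_{3,3}$ minor.

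*It suffices to separate pairs inside bags.* Here we build on the particle method of [OAI26b]. The particle update, the reservations, the anchors, and the height-gap test based on [CKR10] all come from that paper. We adapt the method to bags of unbounded size and give a quantitative analysis of a rule for keeping anchors.

*Exceptional torsos cost little.* Particles absorb a Lipschitz function on each bag at no cumulative cost. In an exceptional torso we therefore use Rao's random functions near the $2^m$ heaviest children, at a cost of about $\sqrt m$. Elsewhere we use an $\ell_1$ embedding of the torso. An edge pays for this only about $(\log\gamma)/m$ times. Balancing the two costs gives the exponent $1/3$.

### 1.2 Related Work

Terminals on one face embed isometrically [OS81]. Krauthgamer, Lee and Rika [KLR19] gave a bound logarithmic in the size of a face cover, which [Fil20] improved using shortest path decompositions [AFGN22]. Lee and Sidiropoulos [LS09] reduced the GNRS conjecture to the planar case together with closure under $k$-sums. Lee and Poore [LP13] proved closure under $2$-sums for finite families. Corollary 2 gives closure under all clique-sums for planar graphs together with graphs of bounded treewidth.

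## 2 Preliminaries

Graphs are finite and connected, and logarithms are in base $2$. Constants may depend on $r$ and $k$, and we assume $k\ge4$.

An *$\ell_1$-metric* is a nonnegative combination of cut pseudometrics, or equivalently a pseudometric of the form $\|f(x)-f(y)\|_1$. These form a closed convex cone, so we may take limits and expectations. An inequality $\nu\le Cd$ need only be checked on edges. For a real function $g$ and a nonempty set $A$, write
$$\partial g(x,y)=|g(x)-g(y)|,\qquad d_A(x,y)=\min\{d(x,y),\ d(x,A)+d(y,A)\}.$$
The first is an $\ell_1$-metric. The second is the pseudometric obtained by collapsing $A$ to a point.

A graph is *$k$-almost-embeddable* if deleting at most $k$ *apex* vertices leaves a graph drawn on a surface of Euler genus at most $k$, apart from at most $k$ vortices of width at most $k$. We use three known results.

**Theorem A** ([OAI26a]). *There is a constant $C_0$ such that every weighted planar graph carries an $\ell_1$-metric $\nu$ with $d/C_0\le\nu\le d$. The same holds for $k$-almost-embeddable graphs, with a constant depending on $k$.*

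The second assertion is a corollary in [OAI26a], obtained with [OAI26b] and [LS09]. It is not needed for Corollary 2. By taking limits, zero lengths are allowed.

**Theorem B** ([KPR93, Rao99]). *There is $\beta=\beta(r)\ge1$ such that, for every weighted $K_r$-minor-free graph and every $R>0$, some random vertex set $Z$ satisfies*
$$\Pr[\,y\in Z\text{ and }d(x,Z)\ge R/\beta\,]\ge1/8\qquad\text{whenever }d(x,y)\ge R.$$

To obtain $Z$, take a padded partition into clusters of diameter less than $R$ and select each cluster with probability $1/2$.

**Theorem C** ([CKR10, Theorem 4.4]). *For every $w$ there is $A(w)\ge1$ with the following property. Let $X_0,\dots,X_p$ be a Markov chain with at most $w$ states per layer, and two states in each end layer. Suppose the layers carry fixed-point-free involutions that together preserve the joint law. Give the arc from $a$ in layer $i-1$ to $b$ in layer $i$ the capacity $\Pr[X_{i-1}=a,X_i=b]$. Then every flow from a state $a$ of the first layer to a state $b$ of the last has value at most $A(w)\Pr[X_0=a,X_p=b]$.*

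**The decomposition.** Fix $G$ and its decomposition, with bags $B_t$. Suppose a drawing of a planar torso has a triangle with vertices on both sides. Split the node into two along that triangle. Each intersection with a neighboring bag is a clique, so it lies in one of the two parts. Repeating this leaves $\gamma$ unchanged and removes all such triangles.

Call a node *small* if its bag has at most $k$ vertices, and *planar* if it is neither small nor exceptional. The torso of a planar node now contains no $K_4$, and each of its triangles bounds a face. So each intersection with a neighboring bag has at most three vertices, all on one face.

Root the tree, and let $S_t$ be the intersection of $B_t$ with its parent bag. At the root, let $S_t$ be one vertex of the bag. Since $G$ is connected, we may assume every $S_t$ is nonempty. Let $V_t$ be the union of the bags in the subtree of $t$. Put
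$$O_t=(V\setminus V_t)\cup S_t,\qquad d_t=d_{S_t}.$$
Every path from $V_t$ to $O_t$ meets $S_t$. If each torso edge $uv$ has length $d(u,v)$, then the torso's metric is $d$ restricted to $B_t$.

**Gluing.** A *law* on a set $X$ is a finite measure on the labelings $\{0,1\}^X$ that is invariant under complementation. Its *metric* assigns to $x,y$ the mass of the labelings that separate them. Its *trace* on a subset is its marginal there.

Laws $\mu_t$ on the bags are *consistent* if, on each $S_t$, the traces of $\mu_t$ and of its parent's law agree on nonconstant labelings. Add mass to the two constant labelings until all the laws have the same total mass. The traces then agree completely.

Now sample the root bag, and then each bag conditionally on the labels of $S_t$. This gives the *glued law* on $V$. Its trace on $B_t$ is $\mu_t$. The labels on $V_t$ and on $O_t$ are independent given those on $S_t$.

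## 3 Lossless Extension from a Face

In the first two lemmas, $d$ is the metric of a planar graph $H$.

**Lemma 4.** *Let $H$ have nonnegative lengths, and let $st$ be an edge of length $d(s,t)$. There is an $\ell_1$-metric $\nu$ with $d/C_0\le\nu\le d$ and $\nu(s,t)=d(s,t)$.*

*Proof.* Contract the edges of length zero. If this identifies $s$ and $t$, Theorem A suffices. Otherwise shorten each edge to the distance between its ends.

Start with one copy of $H$. On each of its edges glue a scaled copy of $H$, identifying that edge with the copy's edge $st$, called its *base*. Repeat on the new copies, for $m$ generations. The resulting graph is planar, and every copy sits in it isometrically. Apply Theorem A, and call $\nu(e)/d(e)\in[1/C_0,1]$ the *stretch* of an edge $e$.

From the first copy, pass repeatedly to the copy glued on an edge of largest stretch. In one of the first $m$ copies visited, the largest stretch is at most $C_0^{1/m}$ times the stretch of the base. Restrict $\nu$ to this copy, rescale it to $H$, and divide by that largest stretch. This gives $d/C_0\le\nu\le d$ and $\nu(s,t)\ge C_0^{-1/m}d(s,t)$. Let $m\to\infty$. ∎

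Let $S$ be a set of at most three points in a metric space, and let $\nu_0\le d$ be a pseudometric on $S$. Choose $\rho_z\ge0$ with $\nu_0(z,z')=\rho_z+\rho_{z'}$ for distinct $z,z'\in S$. Put $\varphi_z=\max\{0,\rho_z-d(\cdot,z)\}$. At most one $\varphi_z$ is positive at any point. If $\varphi_z(x)$ and $\varphi_{z'}(y)$ are positive with $z\ne z'$, their sum is at most $d(z,z')-d(x,z)-d(y,z')\le d(x,y)$. Hence
$$\sum_{z\in S}\partial\varphi_z\le d,\qquad\text{and this sum equals }\nu_0\text{ on }S.\tag{1}$$

**Lemma 5.** *Let $S$ be a nonempty set of at most three vertices on one face of $H$. Every pseudometric $\nu_0\le d$ on $S$ extends to an $\ell_1$-metric $\nu$ on $H$ with $d_S/(30C_0)\le\nu\le d$.*

*Proof.* We may assume $S=\{a,b,c\}$. Otherwise attach pendant vertices to some $a\in S$ inside the face, at $\nu_0$-distance zero from $a$.

Regard edges as intervals, and let $U_z$ be the closed ball of radius $\rho_z$ around $z$. Subdivide so that each edge either lies in $U_z$ or misses the open ball.

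Form $H_c$ by giving length zero to the edges in $U_c$, and adding inside the face the edges $ac$, $cb$, $ab$ of lengths $\rho_a$, $\rho_b$, $\rho_a+\rho_b$. The function $\varphi_a-\varphi_b$ vanishes on $U_c$, so by (1) it is $1$-Lipschitz on $H_c$. Thus $a$ and $b$ are at distance $\rho_a+\rho_b$ in $H_c$.

Let $\nu'$ be given by Lemma 4 for the edge $ab$ of $H_c$. The triangle inequality forces $\nu'(a,c)=\rho_a$ and $\nu'(c,b)=\rho_b$. So $\nu_c=\nu'+\partial\varphi_c$ extends $\nu_0$. On each edge of $H$ one of the two summands vanishes, so $\nu_c\le d$. Every shortened or added edge has both ends in $U_c\cup S$, so
$$\nu_c\ge d_{U_c\cup S}/C_0+\partial\varphi_c .$$
Define $\nu_a,\nu_b$ in the same way, and put $\nu=(\nu_a+\nu_b+\nu_c)/3$.

Suppose $\nu(x,y)<\eta/(3C_0)$, where $\eta=d_S(x,y)/10$. Since $d(x,y)\ge10\eta$, for each $z\in S$ we get
$$d(x,U_z\cup S)+d(y,U_z\cup S)<\eta,\qquad\partial\varphi_z(x,y)<\eta .$$
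We may assume $d(x,S)\ge5\eta$. Then $x$ is at distance less than $\eta$ from each $U_z$, so $\rho_z>4\eta$. As $\varphi_z$ vanishes on the other two balls, $\varphi_z(x)<\eta$. Hence $\varphi_z(y)<2\eta$ and $d(y,z)>2\eta$ for each $z$. So $y$ is also at distance less than $\eta$ from each $U_z$, and $\varphi_z(y)<\eta$. We conclude that
$$|d(x,z)-\rho_z|<\eta\quad\text{and}\quad|d(y,z)-\rho_z|<\eta\qquad(z\in S).$$

Let $U'_z$ be the closed ball of radius $\rho_z-2\eta$ around $z$. These balls are connected and disjoint, and they avoid $x$ and $y$. Follow a shortest path from $x$ toward $z$ until it reaches $U'_z$. This segment has length less than $3\eta$. Its points are within $\rho_z+\eta$ of $z$, so it avoids the other two balls $U'_{z'}$.

The three segments, without their last points, form a connected set adjacent to all three balls. The same construction at $y$ gives a second such set, disjoint from the first because $d(x,y)\ge10\eta$. A new vertex in the face, joined to $a,b,c$, gives a third. This is a $K_{3,3}$ minor in a planar graph, a contradiction. ∎

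We return to $G$.

**Lemma 6.** *There is an $\ell_1$-metric $\nu\le d$ on $V$ such that $\nu\ge d_t/(30C_0)$ on the bag of every planar node $t$.*

*Proof.* Contract every tree edge that has no planar endpoint, merging the bags. Adjacent bags now share at most three vertices.

Go down from the root, extending the parent's metric from $S_t$ to $B_t$. Use Lemma 5 at planar nodes and (1) at the others. On at most three points, a metric determines the masses of the nonconstant labelings in any law that represents it. So the bag metrics are represented by consistent laws. Glue them. ∎

## 4 Particles

The *sweep* of a function $F$ is the law obtained as follows. Take $\theta$ from Lebesgue measure on $[-M,M]$, label $v$ by $\mathbf 1[F(v)>\theta]$, and complement with probability $1/2$. We choose $M$ to exceed, by the diameter of $G$, the absolute values of all functions used. The metric of the sweep is $\partial F$.

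A list of functions $F_1,\dots,F_N$ on $V$, called *particles*, is *balanced* if $\sum_{i\in I}F_i$ is $|I|(N-|I|)$-Lipschitz for every $I\subseteq\{1,\dots,N\}$. The zero list is balanced. In a balanced list each particle is $N$-Lipschitz.

To *update* two particles with a function $g$ is to replace them by $f+g$ and $f-g$, where $f$ is their average. Afterwards
$$\partial(f+g)+\partial(f-g)\ge2\,\partial g.\tag{2}$$

**Lemma 7** ([OAI26b]). *(i) An update with a $1$-Lipschitz $g$ keeps a list balanced.*

*(ii) Let $|S|\le k$. Among more than $k!$ particles there are two such that updating them with any $g$ vanishing on $S$ preserves the trace on $S$ of the sum of their sweeps.*

*Proof.* (i) Only sets $I$ containing exactly one of the two particles are affected. Let $|I|=j$. The new sum is $\pm g$ plus the average of two old sums, over sets of sizes $j-1$ and $j+1$. Its Lipschitz constant is at most
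$$1+\tfrac12\big[(j-1)(N-j+1)+(j+1)(N-j-1)\big]=j(N-j).$$

(ii) Two of the particles are nondecreasing along the same ordering of $S$. Among such functions, the trace of the sweep is affine in the function. Both $f+g$ and $f-g$ equal $f$ on $S$. ∎

The next lemma handles functions that are Lipschitz only most of the time.

**Lemma 8.** *For each node $t$ let $g_t$ be a random function on $B_t$ that vanishes on $S_t$ and satisfies $\mathbb E\,\partial g_t\le d$. For a child $u$ of $t$, let $\lambda_u$ be the Lipschitz constant of $g_t$ on $S_u$, and put $\varepsilon_u=\mathbb E[\lambda_u\mathbf 1_{\lambda_u>1}]$. Suppose the $\varepsilon_u$ sum to at most $\sigma$ along every path from the root. Then there is an $\ell_1$-metric $\nu\le O(1+\sigma)\,d$ on $V$ with $\nu\ge\mathbb E\,\partial g_t$ on every $B_t$.*

*Proof.* Fix the outcomes of all the $g_t$, and let $N=k!+1$. Each node $t$ receives a balanced list of $N$ particles; the root receives the zero list. It chooses two particles by Lemma 7(ii) for $S_t$, and updates them with $g_t$ on $B_t$. Its law is the sum of the sweeps of the updated list and of all lists *retired* at $t$ or above.

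For a child $u$, extend $g_t|_{S_u}$ to a $\lambda_u$-Lipschitz function on $V$, and perform the same update with this extension instead. If $\lambda_u\le1$, the resulting list is balanced, and $u$ receives it. If $\lambda_u>1$, this list is retired at $u$, and $u$ receives the zero list. By Lemma 7(ii) the bag laws are consistent. Glue them.

On $B_t$ the glued metric is at least $2\partial g_t$, by (2). It is at most
$$N^2d+2\partial g_t+\sum_u(N^2+2\lambda_u)\mathbf 1_{\lambda_u>1}\,d,$$
where $u$ ranges over the non-root nodes on the path from the root to $t$. Take expectations, and recall that every edge lies in a bag. ∎

## 5 From Bags to the Whole Graph

**Theorem 9.** *Let $\Lambda\ge1$. Suppose an $\ell_1$-metric $\nu\le\Lambda d$ on $V$ satisfies $\nu\ge d_t$ on every bag $B_t$. Then $G$ embeds into $\ell_1$ with distortion $O(\Lambda)$.*

We construct an $\ell_1$-metric $\nu^*=O(d)$ such that $\nu+\Lambda\nu^*=\Omega(d)$.

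### 5.1 The construction

Set
$$N_0=2k^2+2,\qquad N=k!+8k^2+5,\qquad c_1=\frac1{16k^3},\qquad b=\frac1{2A(2^k)}.$$
Choose $Q\ge1024$ with $N^2/Q\le bc_1/4$.

A balanced list of $N$ particles is passed down the tree, starting from the zero list. To *launch* a $1$-Lipschitz function $g$ at $t$, where $g$ vanishes on $S_t$, is to update two unreserved particles with $g$ as in Lemma 7(ii), and then *reserve* them. Reserved particles are not changed until they are released. Each node first releases some inherited pairs and then makes its launches, with fresh randomness. There are two kinds of pairs.

*Scale pairs.* An integer $j$ is *active* at $t$ if two vertices of $S_t$ are at distance in $[2^j,2^{j+3})$. At most $2k^2$ integers are active at a node, and none at the root. If $j$ is active at $t$ but not at its parent, launch $d(\cdot,Z\cup S_t)$, with $Z$ from Theorem B for $R=2^j$. Release this pair when $j$ stops being active.

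*Anchors.* Every node $t$ launches
$$g(v)=\min_{a\in S_t}\xi_a\,d(v,a),$$
with independent $\xi_a$ uniform in $[1/2,1]$. We call this pair *anchor $t$*, and say it is *alive* while reserved. The *candidates* at $t$ are $t$ and the anchors alive at its parent. The following are alive at $t$, and the other candidates are released:

- the root anchor and anchor $t$;
- for all distinct $v,w\in S_t$ and each threshold $\theta\in\{16Q\,d(v,w),\ d(v,w)/(16Q)\}$, the highest candidate $s$ with $d(v,S_s)\le\theta$.

This rule is deterministic and keeps at most $N_0$ anchors. Hence more than $k!$ particles are unreserved at every launch.

The law of $B_t$ is the sum of the sweeps of its particles, after its launches. These laws are consistent by Lemma 7. Let $D$ be the metric of the glued law, and put $\nu^*=\mathbb E D$. In every outcome, $D\le N^2d$.

### 5.2 Separating a vertex from the outside

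**Lemma 10.** *Let $t_0,\dots,t_p$ be a descending path, $y\in O_{t_0}$ and $z\in B_{t_p}$. Suppose $F$ is a particle at all these nodes, and $|F(z)-F(q)|\ge\delta$ for all $q\in S_{t_0}$, where $0<\delta\le\operatorname{diam}G$. Then $D(y,z)\ge b\delta$.*

*Proof.* Under the normalized glued law, the labelings of $\{y\},S_{t_0},\dots,S_{t_p},\{z\}$ form a Markov chain. It has at most $2^k$ states per layer and is invariant under complementation. We measure capacities in unnormalized mass.

All thresholds in $(F(z)-\delta,F(z)+\delta)$ give the same labeling $\omega$ of $S_{t_0}$, so $\omega$ has mass at least $\delta$. For some $i\in\{0,1\}$, the arc from label $i$ at $y$ to $\omega$ has capacity at least $\delta/2$.

Half of these thresholds give $z$ the label $1-i$. The sweep of $F$ is a summand of every bag law on the path, so they define a flow of value $\delta/2$ from $\omega$ to that label. Prefix the arc above and apply Theorem C. ∎

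**Lemma 11.** *If $x\in V_t$ and $y\in O_t$, then $\nu^*(x,y)=\Omega(d(x,S_t))$.*

*Proof.* Let $t=t_0,\dots,t_p$ be a descending path with $x\in B_{t_p}$. Put $\rho_i=d(x,S_{t_i})$ and $\rho_{p+1}=0$. This sequence is nonincreasing. Assume $R=\rho_0>0$.

Call an anchor $s$ *clear at $t_i$* if
$$|d(x,a)-d(q,a)|\ge\rho_i/2$$
for all $q\in S_{t_i}$ and all $a\in S_s$ with $d(x,a)\le2d(x,S_s)$. A *test at $i$* is an anchor $s$ that is alive at $t_i,\dots,t_j$ for some $j\ge i$ with $\rho_{j+1}\le\rho_i/Q$, and that either equals $t_i$ or is clear at $t_i$.

**Step 1: a test at $i$ gives $\nu^*(x,y)\ge bc_1\rho_i/8$.** Let $F=f+g$ be a particle of anchor $s$. Condition on $f$, which is determined before the multipliers $\xi_a$ of $s$ are drawn. For $q\in S_{t_i}$,
$$F(x)-F(q)=f(x)-f(q)+\xi_a d(x,a)-\xi_{a'}d(q,a'),$$
where $a,a'\in S_s$ attain the two minima. Necessarily $d(x,a)\le2d(x,S_s)$, and $a'=q$ if $s=t_i$.

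Fix any triple $(q,a,a')$ satisfying these conditions. The coefficient of $\xi_a$ on the right is $d(x,a)$ if $a\ne a'$, and $d(x,a)-d(q,a)$ if $a=a'$. Its absolute value is at least $\rho_i/2$. So the right side has absolute value below $c_1\rho_i$ with probability at most $8c_1$. There are at most $k^3$ triples. Hence, with probability at least $1/2$, we have $|F(x)-F(q)|\ge c_1\rho_i$ for all $q\in S_{t_i}$.

Choose $z\in B_{t_j}$ with $d(x,z)=\rho_{j+1}\le\rho_i/Q$. Then $|F(x)-F(z)|\le c_1\rho_i/2$. On the event above, Lemma 10 gives $D(y,z)\ge bc_1\rho_i/2$. Since $D(x,z)\le N^2\rho_i/Q\le bc_1\rho_i/4$, Step 1 follows.

**Step 2: there is a test at some $i$ with $\rho_i\ge\varepsilon R$, where $\varepsilon=Q^{-4N_0-5}$.** Suppose not. Then
$$\text{if anchor }t_h\text{ is alive at }t_j\text{ and }\rho_h\ge\varepsilon R,\text{ then }\rho_h<Q\rho_{j+1}.\tag{3}$$
In particular $t_0$ is not the root, whose anchor is never released.

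For $n\le4N_0+4$, let $i_n$ be the first index with $\rho_{i_n}\le RQ^{-n}$. By (3) with $h=j$,
$$RQ^{-n-1}<\rho_{i_n}\le RQ^{-n}.$$

Call anchors above $t_0$ *old*, and the others *new*. The set of old anchors alive at $t_i$ is nonempty, has at most $N_0$ members, and only shrinks as $i$ grows. So for some $n\in\{4,8,\dots,4N_0\}$ it is constant for $i_n\le i\le i_{n+4}$. Let $s$ be its lowest member, and put $\delta=d(x,S_s)\ge R$.

Fix $i$ with $i_n<i\le i_{n+2}$, and write $\rho=\rho_i$. Then $Q\rho_{i_{n+4}}<\rho\le\delta/Q^4$. Since $s$ is not a test at $i$, it is not clear at $t_i$. Let $v\in S_{t_i}$ be nearest to $x$.

We claim that some threshold for a pair $(v,w)$ at $t_i$ lies in $[2Q\rho,\delta/2]$. Otherwise no distance $d(v,w)$, with $w\in S_{t_i}$, lies in
$$[\rho/8,\ \delta/(32Q)]\cup[32Q^2\rho,\ 8Q\delta].$$
These intervals overlap. So each vertex of $S_{t_i}$ is either *near*, at distance less than $\rho/8$ from $v$, or *far*, at distance more than $8\delta$.

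Take $a\in S_s$ with $d(x,a)\le2\delta$. A shortest path from $a$ to $x$ meets $S_{t_i}$, necessarily at a near vertex. Hence every near $q$ satisfies $d(q,a)\le d(x,a)-\rho+\rho/4$. Every far $q$ satisfies $d(q,a)\ge8\delta-\rho-2\delta\ge d(x,a)+\rho$. So $s$ is clear at $t_i$, a contradiction. This proves the claim.

Every old candidate $s'$ at $t_i$ has $d(v,S_{s'})\ge\delta-\rho>\delta/2$. By (3), every new candidate $s'$ has $d(v,S_{s'})\le Q\rho+\rho\le2Q\rho$. So the threshold from the claim keeps the highest new candidate alive.

This holds for all $i_n<i\le i_{n+2}$. Therefore the highest new anchor $t_h$ alive at $t_{i_n}$ is still alive at $t_{i_{n+2}}$. But $\rho_h\ge\rho_{i_n}>Q\rho_{i_{n+2}}$, contradicting (3). ∎

### 5.3 Proof of Theorem 9

Fix $x\ne y$. Put $R=d(x,y)$ and $\tau=\nu^*(x,y)$. We show that $R=O(\nu(x,y)+\Lambda\tau)$. We may assume that $\tau/R$ is below a sufficiently small constant. Define $j$ by $2^{j+1}\le R<2^{j+2}$.

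We first find a node $p$ at which $j$ is not active, and vertices $x',y'\in B_p$ within distance $O(\tau)$ of $x,y$.

Let $t$ be the lowest common ancestor of the highest node containing $x$ and the highest node containing $y$. Either $x\in B_t$, or some child $u$ of $t$ has $x\in V_u$ and $y\in O_u$. The same holds with $x$ and $y$ exchanged. By Lemma 11 there are $x_1,y_1\in B_t$ within $O(\tau)$ of $x,y$. If $j$ is not active at $t$, take $p=t$.

Otherwise let $s$ be the node that launched the scale pair for $j$ that is reserved at $t$. Since $d(x_1,y_1)\ge2^j$, Theorem B and (2) give
$$\nu^*(x_1,y_1)\ge\tfrac14\min\{2^j/\beta,\ d(x_1,S_s)\},$$
and the same bound with $d(y_1,S_s)$. The left side is $O(\tau)$, which is less than $2^j/(4\beta)$. So both $x_1$ and $y_1$ are within $O(\tau)$ of $S_s$. Take $p$ to be the parent of $s$.

In both cases we may assume that $d(x,x')$ and $d(y,y')$ are at most $R/16$. If $d(x',S_p)+d(y',S_p)<R/4$, then two vertices of $S_p$ are at distance in $[5R/8,11R/8]$, and $j$ is active at $p$. Hence $d_p(x',y')\ge R/4$, and
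$$\nu(x,y)\ge\nu(x',y')-O(\Lambda\tau)\ge R/4-O(\Lambda\tau).$$
Thus $\nu+\Lambda\nu^*$ lies between $\Omega(d)$ and $O(\Lambda)\,d$. ∎

## 6 Exceptional Bags

For $z\in B_t$ define $h_z(v)=d_t(v,z)-d(z,S_t)$. This function is $1$-Lipschitz and vanishes on $S_t$. It satisfies
$$\partial h_z(x,y)\ge d_t(x,y)-2d(x,z).\tag{4}$$

**Lemma 12.** *There is a constant $C_2$ with the following property. Let $m\ge1$ and $S_t\subseteq S\subseteq K\subseteq B_t$, with $|S|\le2k$ and $|K|\le k(2^m+2)$. Then there are random functions $g^1,g^2,g^3$ on $B_t$ such that:*

1. *$g^1$ vanishes on $S_t$ and is $1$-Lipschitz.*
2. *$g^2$ vanishes on $S$ and $\mathbb E\,\partial g^2\le\sqrt{C_2m}\,d$. For all $x,y$ and $s>0$,*
$$\Pr[\partial g^2(x,y)>s\,d(x,y)]\le2e^{-s^2/(2C_2m)}.$$
3. *$g^3$ vanishes on $K$ and $\mathbb E\,\partial g^3\le d$.*
4. *$\mathbb E[\partial g^1+\partial g^2+\partial g^3]=\Omega(d_t)$.*

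*Proof.* Let $g^1=h_z$ with $z$ uniform in $S$.

For $g^3$, join a new apex to $K$ in the torso by edges of length zero. The result is $(k+1)$-almost-embeddable, and its metric on $B_t$ is $d_K$. Theorem A gives a combination $\sum_Ww_W\,\partial\mathbf 1_W$ lying between $\Omega(d_K)$ and $d_K$. After complementing, each $W$ avoids $K$. With $w=\sum_Ww_W$, let $g^3=w\mathbf 1_W$ with probability $w_W/w$ (and $g^3=0$ if $w=0$).

For $g^2$ we follow Rao, with the usual contraction of short distances. Let $R$ range over the powers of two between one eighth of the least positive distance and the diameter. Let $d^R$ be the largest pseudometric at most $d$ in which every ball of radius $R/(4\beta|K|)$ around a point of $K$ has diameter zero. A shortest chain uses each such ball at most once, so $d^R\ge d-R/(2\beta)$.

With $Z_R$ from Theorem B and independent uniform signs $\zeta_R$, put
$$Y_R=Z_R\cup S\cup\{v:d(v,K)\ge2R\},\qquad\psi_R=\min\{R,\ d^R(\cdot,Y_R)\},\qquad g^2=\sum_R\zeta_R\psi_R .$$

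Fix $x\ne y$, and put $\delta=d(x,K)+d(x,y)$. Always $\partial\psi_R(x,y)\le\min\{R,d(x,y)\}$. If $R\ge4\beta|K|\delta$, the two points lie in one collapsed ball. If $d(x,y)<R\le\delta/4$, both lie in $Y_R$. In either case $\partial\psi_R(x,y)=0$.

The scales $R\le d(x,y)$ contribute a geometric series, and only $O(m)$ other scales remain. So $\sum_R\partial\psi_R(x,y)^2\le C_2m\,d(x,y)^2$. Item 2 follows from the Cauchy–Schwarz and Hoeffding inequalities, conditionally on the sets $Z_R$. Symmetry of the signs also gives $\mathbb E\,\partial g^2\ge\mathbb E\,\partial\psi_R$ for every $R$.

For item 4, let $R_0=d_t(x,y)>0$, and choose the scale $R\in(R_0/8,R_0/4]$. There are three cases.

- If $d(x,S)\le R$, then (4) gives $\mathbb E\,\partial g^1(x,y)\ge R_0/(4k)$.
- If $d(x,K)>R$, then $d_K(x,y)\ge R$, so $\mathbb E\,\partial g^3(x,y)=\Omega(R)$.
- Otherwise $d(x,K)\le R<d(x,S)$. With probability at least $1/8$ we have $y\in Y_R$ and $d(x,Y_R)\ge R/\beta$. Then $\psi_R(y)=0$ and $\psi_R(x)\ge R/(2\beta)$. So $\mathbb E\,\partial g^2(x,y)\ge R/(16\beta)$. ∎

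## 7 Embedding Parametrized by Exceptional Nodes: Proof of Theorem 1

Recall that $L=\log(\gamma+4)\ge2$. Put
$$m=\big\lceil L^{2/3}(\log L)^{-1/3}\big\rceil,\qquad\Lambda=C_3(L\log L)^{1/3}.$$
Take the constant $C_3$ large enough that $\Lambda\ge1$, $\Lambda\ge L/m$ and $\Lambda^2\ge2C_2m\ln L$. We choose the functions $g_t$ for Lemma 8.

At a planar node let $g_t=0$. At a small node let $g_t=h_z$, with $z$ uniform in $B_t$. Then $\mathbb E\,\partial g_t\ge d_t/k$ by (4). The children of these nodes have $\varepsilon_u=0$.

Let $w(t)$ count the exceptional nodes in the subtree of $t$, and let $t$ be exceptional. If it has children, call one with largest $w$ *principal*. Call a child $u$ *heavy* if $w(u)\ge2^{-m}w(t)$, and *light* otherwise. There are at most $2^m$ heavy children.

Let $S$ be the union of $S_t$ and the set $S_u$ of the principal child. Let $K$ be the union of $S$ and the sets $S_u$ of the heavy children. Apply Lemma 12, and let $g_t$ be one of $g^1$, $g^2/\Lambda$, $g^3/\Lambda$, chosen uniformly. Then
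$$\Omega(d_t/\Lambda)\le\mathbb E\,\partial g_t\le d .$$

**Expansion.** We bound the sum of the $\varepsilon_u$ along a path from the root. The function $g^1$ contributes nothing.

The function $g^2/\Lambda$ contributes nothing at a principal child. At another child, take distinct $x,y\in S_u$, and put $X=\partial g^2(x,y)/(\Lambda d(x,y))$. Then $\Pr[X>s]\le2L^{-s^2}$, so $\mathbb E[X\mathbf 1_{X>1}]\le5/L$. Summing over pairs bounds the contribution by $5k^2/L$. A step to a non-principal child at least halves $w$, so a path has at most $L+1$ such steps out of exceptional nodes.

The function $g^3/\Lambda$ contributes nothing at a heavy child, and at most $k^2/\Lambda$ at a light one. A path has at most $L/m+1$ light steps out of exceptional nodes.

Altogether,
$$\sigma\le\frac{5k^2(L+1)}{L}+\frac{k^2(L/m+1)}{\Lambda}=O(1).$$

**Contraction.** Multiply the metric of Lemma 8 by a large constant times $\Lambda$, and add $30C_0$ times the metric of Lemma 6. The sum is $O(\Lambda)\,d$, and it is at least $d_t$ on every bag $B_t$. Theorem 9 completes the proof. ∎

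**Proof of Corollary 2.** Such a clique-sum excludes $K_{\max\{5,k+1\}}$. It has a tree decomposition whose torsos are planar or have treewidth less than $k$. Refine the latter into bags of size at most $k$. Then $\gamma=0$, and Theorem 1 applies. If $H$ can be drawn with at most one crossing, every $H$-minor-free graph is such a clique-sum for some $k=k(H)$ [RS93]. ∎

**Proof of Corollary 3.** The bag of an exceptional node $t$ contains a vertex outside $S_t$, and $t$ is the highest node containing that vertex. So $\gamma\le n$. Together with [RS03] and Theorem 1, this proves the claim when all vertices are terminals.

In general, by [EGK+14] there is a random weighted minor $G'$ of $G$, on the terminals alone, with $d_{G'}\ge d$ and $\mathbb E\,d_{G'}\le O_r(1)\,d$. Embed each $G'$ and average the resulting $\ell_1$-metrics. ∎

For the flow-cut gap, the terminal embedding extends to all of $V$ with a further factor $O_r(1)$ in its Lipschitz constant [LN05]. The standard duality [LLR95] then applies.

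**Remark (what remains open).** The optimal statement would remove the dependence on $\gamma$ from Theorem 1. That is the GNRS conjecture, and we do not prove it. Two apices already show the difficulty.

Let $h$ be any $1$-Lipschitz function on a planar graph, and let $T$ be large. Join new vertices $s,t$ to each $v$ by edges of lengths $T+h(v)$ and $T-h(v)$, and to each other by an edge of length $2T$. Iterated edge replacements of this graph exclude $K_7$. By the proof of Lemma 4, the conjecture would give an $\ell_1$-metric $\Omega(d)\le\nu\le d$ on the planar graph that equals $d$ on every edge where $h$ has slope $1$. We do not know how to construct such a metric for arbitrary $h$.

## References

[AFGN22] I. Abraham, A. Filtser, A. Gupta, O. Neiman. Metric embedding via shortest path decompositions. *SIAM J. Comput.* 51, 2022.

[CKR10] E. Chlamtáč, R. Krauthgamer, P. Raghavendra. Approximating sparsest cut in graphs of bounded treewidth. *APPROX*, 2010.

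[EGK+14] M. Englert, A. Gupta, R. Krauthgamer, H. Räcke, I. Talgam-Cohen, K. Talwar. Vertex sparsifiers: new results from old techniques. *SIAM J. Comput.* 43, 2014.

[Fil20] A. Filtser. A face cover perspective to $\ell_1$ embeddings of planar graphs. *SODA*, 2020. arXiv:1903.02758.

[GNRS04] A. Gupta, I. Newman, Y. Rabinovich, A. Sinclair. Cuts, trees and $\ell_1$-embeddings of graphs. *Combinatorica* 24, 2004.

[KLR19] R. Krauthgamer, J. R. Lee, H. Rika. Flow-cut gaps and face covers in planar graphs. *SODA*, 2019.

[KPR93] P. Klein, S. Plotkin, S. Rao. Excluded minors, network decomposition, and multicommodity flow. *STOC*, 1993.

[LLR95] N. Linial, E. London, Y. Rabinovich. The geometry of graphs and some of its algorithmic applications. *Combinatorica* 15, 1995.

[LN05] J. R. Lee, A. Naor. Extending Lipschitz functions via random metric partitions. *Invent. Math.* 160, 2005.

[LP13] J. R. Lee, D. Poore. On the 2-sum embedding conjecture. *SoCG*, 2013.

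[LR10] J. R. Lee, P. Raghavendra. Coarse differentiation and multi-flows in planar graphs. *Discrete Comput. Geom.* 43, 2010.

[LS09] J. R. Lee, A. Sidiropoulos. On the geometry of graphs with a forbidden minor. *STOC*, 2009.

[OAI26a] OpenAI. Planar graph metrics embed into $L_1$ with constant distortion. Preprint, September 2026, github.com/openai/math.

[OAI26b] OpenAI. $L_1$ embeddings of graphs of bounded treewidth. Preprint, September 2026, github.com/openai/math.

[OS81] H. Okamura, P. D. Seymour. Multicommodity flows in planar graphs. *J. Combin. Theory Ser. B* 31, 1981.

[Rao99] S. Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. *SoCG*, 1999.

[RS93] N. Robertson, P. D. Seymour. Excluding a graph with one crossing. In *Graph Structure Theory*, Contemp. Math. 147, 1993.

[RS03] N. Robertson, P. D. Seymour. Graph minors XVI. Excluding a non-planar graph. *J. Combin. Theory Ser. B* 89, 2003.
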